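\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\UU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Measure contraction in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on non-collapsed, infinitesimally Hilbertian spaces of any dimension $n$ the measure contraction property $MCP(K,n)$ is equivalent to the Riemannian curvature-dimension condition $RCD(K,n)$. For $n=2$ such spaces are Alexandrov spaces.
\end{abstract}

\maketitle

\section{Introduction}

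\subsection{The result}
Lytchak and Stadler proved that a non-collapsed $RCD(\kappa,2)$ space has curvature at least $\kappa$ in the sense of Alexandrov, \cite{LS}. We show that the weakest and the strongest of the usual synthetic lower Ricci bounds also coincide on non-collapsed spaces, and that they do so in every dimension.

\begin{thm}\label{thm: main}
Let $n\geq 2$ and let $(X,d,\mathcal H^n)$ be an infinitesimally Hilbertian metric measure space. If it has the measure contraction property $MCP(K,n)$, then it is an $RCD(K,n)$ space.
\end{thm}

The converse is well known, \cite{Sturm2}, \cite{Rajala}. Together with \cite{LS}, the theorem gives:

\begin{cor}\label{cor: two}
An infinitesimally Hilbertian $MCP(\kappa,2)$ space $(X,d,\mathcal H^2)$ is an Alexandrov space of curvature at least $\kappa$.
\end{cor}

We prove a stronger statement. The assumption is only needed locally, and it can be replaced by a Laplace comparison for the distance functions $d_z=d(z,\cdot)$.

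\begin{thm}\label{thm: general}
Let $K\in\R$ and $1<n<\infty$. Let $(X,d,\m)$ be an infinitesimally Hilbertian metric measure space such that
\begin{equation}\label{eq: nc}
\liminf_{r\to 0}\; r^{-n}\,\m(B_r(x))<\infty \quad\text{for $\m$-almost all } x\in X\,.
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item $X$ satisfies $MCP(K,n)$ locally.
\item Every point has an open neighborhood $O$ such that, for all $z\in O$, we have $|\nabla d_z|=1$ almost everywhere on $O$ and
$$\Delta\, d_z^2\leq 2n-\tfrac 23 K\cdot d_z^2 \quad\text{weakly on } O\,.$$
\item $X$ is an $RCD(K,n)$ space.
\end{enumerate}
\end{thm}

In this case $n$ is an integer and $\m$ is a multiple of $\mathcal H^n$, by \cite{DPG}, \cite{BGHZ}.

Condition (2) is often easy to check. The next application makes no assumption on the size or the structure of the singular set, nor on the regularity of harmonic functions; compare \cite{Honda}.

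\begin{cor}\label{cor: manifold}
Let $M$ be a connected, possibly incomplete Riemannian manifold of dimension $n\geq 2$ with $\operatorname{Ric}\geq K$. Assume that almost every pair of points is joined by a minimizing geodesic in $M$. Then the metric completion of $M$, with the Riemannian volume, is an $RCD(K,n)$ space.
\end{cor}

\subsection{Measure contraction and RCD spaces}
The curvature-dimension condition of \cite{Sturm1}, \cite{Sturm2}, \cite{LV} concerns optimal transport between arbitrary measures. Its infinitesimally Hilbertian version, the RCD condition of \cite{AGS2}, \cite{Gigli}, implies the Bochner inequality \cite{EKS}, the splitting theorem \cite{Split} and the non-branching of geodesics \cite{Deng}.

The measure contraction property of \cite{Ohta}, \cite{Sturm2} only concerns transport towards a single point. It is a directional form of the Bishop--Gromov inequality, and in general it is much weaker. The Heisenberg group is infinitesimally Hilbertian and satisfies $MCP(0,5)$, but no curvature-dimension condition, \cite{Juillet}. For any $N>n$, a small closed ball in hyperbolic $n$-space satisfies $MCP(0,N)$. The splitting theorem fails for MCP spaces even topologically, \cite{KR}. In particular, assumption \eqref{eq: nc} cannot be omitted.

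For a smooth manifold of dimension exactly $n$, the condition $MCP(K,n)$ is equivalent to $\operatorname{Ric}\geq K$, \cite{Ohta}, \cite{Sturm2}. The proof reads off the Ricci tensor from a Taylor expansion of the volume element, and this has no meaning on a singular space. Recent work on singular MCP spaces concerns rectifiability, \cite{MMR}, \cite{SLi}, or assumes Busemann convexity in addition, \cite{FT}. To my knowledge, Theorem \ref{thm: main} is new even for $n=2$. It makes the whole theory of RCD spaces available on non-collapsed, infinitesimally Hilbertian MCP spaces.

Alexandrov spaces have the measure contraction property, \cite{Ohta}, \cite{KS}, and are infinitesimally Hilbertian, \cite{KMS}. So Theorem \ref{thm: main} contains the theorem of Petrunin and Zhang--Zhu that they are RCD spaces, \cite{Petrunin}, \cite{ZZ}, with a proof that uses no parallel transport. Spaces with an upper curvature bound are infinitesimally Hilbertian too, \cite{DGPS}. Hence the results of Kapovitch--Ketterer \cite{KK} on non-collapsed $CD(K,n)$ spaces with an upper curvature bound hold under $MCP(K,n)$.

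Normed spaces show that infinitesimal Hilbertianity is needed in Theorem \ref{thm: main}. Whether $MCP(K,n)$ and \eqref{eq: nc} imply $CD(K,n)$ without it is not decided here.

\subsection{Central steps in the proof}
We never construct a Hessian or a curvature tensor. Let us describe the argument for $K=0$.

Take an optimal coupling of two measures $\mu$ and $\nu$, and let the first point of the coupling diffuse for a short time $s$. By the Laplace comparison, the mean value of $d^2/2$ grows by at most $ns$. This bound alone is too weak. However, the new coupling is spread out, so it cannot be optimal. The main point is to compute how much is saved by optimizing it again.

Section \ref{sec: basic} derives the Laplace comparison from measure contraction. Section \ref{sec: heat} adapts two classical estimates: the lower heat kernel bound of Cheeger--Yau \cite{CY} and the weighted $L^2$ bound of Davies \cite{Davies}. Together they limit how many pairs of points can be almost optimal for a given Kantorovich potential.

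Section \ref{sec: gain} is the heart of the proof. By \eqref{eq: nc}, the lower heat kernel bound is asymptotically sharp at almost every point. We deduce that the saving is at least
$$ns\cdot e^{(\Ent \mu-\Ent\nu)/n}+o(s)\,.$$
The resulting estimate is the evolution variational inequality of Erbar--Kuwada--Sturm, \cite{EKS}. Entropies enter our computation in the same way as in the short time expansion of the entropic transport cost in Euclidean space, \cite{ADPZ}, \cite{EMR}.

In Section \ref{sec: convex} we apply this inequality to chains of measures that minimize a discrete energy under a density constraint. This yields the convexity of the entropy and, at the same time, the passage from local to global. That such inequalities imply convexity is an idea of \cite{DS}, and the use of density bounds to select geodesics is inspired by \cite{Rajala}. The corollaries are proved in Section \ref{sec: appl}.

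\section{Basic structure}\label{sec: basic}

\subsection{Notation}
A \emph{metric measure space} is a complete, locally compact geodesic space $(X,d)$ with a Radon measure $\m$ of full support. Closed bounded subsets of $X$ are then compact. Open balls are denoted by $B_r(x)$. We put
$$c(x,z)=c_z(x)=\tfrac12\, d^2(x,z)\,,\qquad k=\tfrac 23K\,.$$
For $\kappa\in\R$, let $\sn_\kappa$ be the solution of $f''+\kappa f=0$ with $f(0)=0$ and $f'(0)=1$.

The quadratic Wasserstein distance is denoted by $W_2$. For a probability measure $\mu=\rho\,\m$ we set
$$\Ent\mu=\int\rho\log\rho\,d\m\,,\qquad \UU(\mu)=e^{-\Ent\mu/n}\,,$$
and $\UU(\mu)=0$ if $\mu$ is not absolutely continuous. On the probability measures supported in a compact set $Y$, the function $\UU$ is upper semi-continuous and at most $\m(Y)^{1/n}$.

\subsection{Setting}
From now on $X$ is infinitesimally Hilbertian and satisfies \eqref{eq: nc}. In particular, $\m$ has no atoms.

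We use the first order calculus of \cite{AGS1}, \cite{AGS2}, \cite{Gigli}, which needs no curvature assumption. The minimal weak upper gradient $|\nabla u|$ is local, and it is bounded by the local Lipschitz constant. Its square is the quadratic form of a bilinear expression $\langle\nabla u,\nabla v\rangle$ satisfying the chain and Leibniz rules. Lipschitz functions with compact support are dense in $W^{1,2}(X)$.

The inequality in Theorem \ref{thm: general} (2) means that
\begin{equation}\label{eq: laplace}
-\int\langle\nabla\varphi,\nabla c_z\rangle\,d\m\leq\int\varphi\cdot(n-kc_z)\,d\m
\end{equation}
for all Lipschitz functions $\varphi\geq0$ with compact support in $O$.

We recall the measure contraction property from \cite{Ohta}. Set $\kappa=K/(n-1)$ and
$$w_t(r)=(1-t)\left(\frac{\sn_\kappa((1-t)r)}{\sn_\kappa(r)}\right)^{n-1}.$$
Let $z\in X$ and let $A$ be a Borel set of finite positive measure, contained in $B_{\pi/\sqrt\kappa}(z)$ if $\kappa>0$. The condition $MCP(K,n)$ asks for a measure $\Pi$ on the geodesics $\gamma:[0,1]\to X$ ending at $z$, such that $\gamma_0$ has distribution $\m|_A$ and
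\begin{equation}\label{eq: mcp}
\int \varphi(\gamma_t)\,w_t(d_z(\gamma_0))\,d\Pi\leq\int\varphi\,d\m
\end{equation}
for all $t\in[0,1]$ and all Borel functions $\varphi\geq0$. It holds \emph{locally} if every point has a neighborhood $O$ such that this is true whenever $z\in O$ and $A\subset O$.

We will verify the RCD condition in the following form. It is \cite[Theorem 3.17]{EKS}, combined with the equivalence of $RCD^*(K,n)$ and $RCD(K,n)$, \cite{CM}, \cite{ZLi}.

\begin{thm}\label{thm: eks}
Let $X$ be infinitesimally Hilbertian. Assume that any two probability measures $\nu_0,\nu_1$ with finite second moments and finite entropy are joined by a $W_2$-geodesic $(\nu_t)$ such that, for $\vartheta=\frac Kn W_2^2(\nu_0,\nu_1)$, we have $\vartheta<\pi^2$ and
\begin{equation}\label{eq: cde}
\UU(\nu_t)\geq\frac{\sn_\vartheta(1-t)}{\sn_\vartheta(1)}\,\UU(\nu_0)+\frac{\sn_\vartheta(t)}{\sn_\vartheta(1)}\,\UU(\nu_1)\,,\qquad 0\leq t\leq 1\,.
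\end{equation}
Then $X$ is an $RCD(K,n)$ space.
\end{thm}

\subsection{Laplace comparison}
As mentioned above, (3) implies (1) in Theorem \ref{thm: general}. The next step follows the proof of the Laplace comparison in \cite{Gigli}.

\begin{lem}\label{lem: mcp}
In Theorem \ref{thm: general}, condition (1) implies condition (2).
\end{lem}

\begin{proof}
Let $A=B_R(z)$ be a ball to which \eqref{eq: mcp} applies, with $R<\pi/\sqrt\kappa$ if $\kappa>0$. The radius $R$ can be chosen locally uniformly in $z$. So it suffices to prove that $|\nabla d_z|=1$ and \eqref{eq: laplace} hold on $A$.

For $t\leq\frac12$, the distributions of $\gamma_t$ under $\Pi$ are concentrated on $A$ and have uniformly bounded densities. Thus $\Pi$ is a test plan on $[0,\frac12]$. Moreover, $\int h(\gamma_t)\,d\Pi\to\int_Ah\,d\m$ as $t\to0$, for every bounded Borel function $h$. The speed of $\gamma$ is $d_z(\gamma_0)$. By the upper gradient inequality and Young's inequality, every locally Lipschitz function $F$ satisfies
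\begin{equation}\label{eq: young}
\limsup_{t\to0}\int\frac{F(\gamma_0)-F(\gamma_t)}{t}\,d\Pi\leq\frac12\int_A\big(|\nabla F|^2+d_z^2\big)\,d\m\,.
\end{equation}
For $F=c_z$ the expression on the left converges to $\int_Ad_z^2\,d\m$. Since $|\nabla c_z|\leq d_z$, we get $|\nabla d_z|=1$ almost everywhere on $A$.

Let $\varphi\geq0$ be Lipschitz with compact support in $A$. Insert $F=c_z+\delta\varphi$ in \eqref{eq: young}, divide by $\delta$ and let $\delta\downarrow0$. This gives
$$\limsup_{t\to0}\int\frac{\varphi(\gamma_0)-\varphi(\gamma_t)}{t}\,d\Pi\leq\int\langle\nabla\varphi,\nabla c_z\rangle\,d\m\,.$$
By \eqref{eq: mcp}, the integral on the left is at least
$$\int\varphi(\gamma_t)\,\frac{w_t(d_z(\gamma_0))-1}{t}\,d\Pi\,.$$
Uniformly for $r\leq R$, we have
$$\lim_{t\to0}\frac{1-w_t(r)}{t}=1+(n-1)\,\frac{r\,\sn_\kappa'(r)}{\sn_\kappa(r)}\leq n-\frac K3r^2\,,$$
because $r\cot r\leq1-r^2/3$ on $(0,\pi)$ and $r\coth r\leq1+r^2/3$. This proves \eqref{eq: laplace}.
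\end{proof}

It remains to show that (2) implies (3). We assume (2) until the end of Section \ref{sec: convex}.

We fix a compact set $Y_0\subset X$ and denote by $Y$ its closed $1$-neighborhood. We choose $r_0\in(0,1)$ so small that, for all $z\in Y$, the equality $|\nabla d_z|=1$ and the inequality \eqref{eq: laplace} hold on $B_{4r_0}(z)$, and that
$$M:=\tfrac12(3r_0)^2\quad\text{satisfies}\quad kM\leq n\,.$$

Let $z\in Y$, and let $F\in C^2([0,\infty))$ be non-increasing and zero on $[M,\infty)$. Then every non-negative $u\in W^{1,2}(X)$ satisfies
\begin{equation}\label{eq: chain}
\int\langle\nabla F(c_z),\nabla u\rangle\,d\m\leq-\int u\cdot\big(2c_zF''(c_z)+(n-kc_z)F'(c_z)\big)\,d\m\,.
\end{equation}
For Lipschitz $u$ this is \eqref{eq: laplace} with $\varphi=-F'(c_z)\,u$, since $|\nabla c_z|^2=2c_z$. The general case follows by density.

\subsection{Densities}
Let $z\in Y$. Let $\chi\geq 0$ be smooth, non-increasing, constant near $0$ and supported in $[0,1)$. For $r\leq4r_0$ put $I(r)=\int\chi(d_z/r)\,d\m$. Testing \eqref{eq: laplace} with $\chi(d_z/r)$ gives
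$$rI'(r)\leq(n+|k|r^2/2)\,I(r)\,.$$
Letting $\chi$ increase to the characteristic function of $[0,1)$, we see that
\begin{equation}\label{eq: bg}
r\mapsto r^{-n}e^{-|k|r^2/4}\,\m(B_r(z))\quad\text{is non-increasing on }(0,4r_0]\,.
\end{equation}
The compact set $Y_0$ was arbitrary. Hence $\m$ is locally doubling, and the Lebesgue differentiation theorem holds on $X$. Moreover, the density
$$\theta(x)=\lim_{r\to0}\frac{\m(B_r(x))}{\omega_nr^n}\,,\qquad\omega_n=\frac{\pi^{n/2}}{\Gamma(\frac n2+1)}\,,$$
exists and is positive at every point. By \eqref{eq: nc}, it is finite almost everywhere.

Consider the measure $d\mathfrak g=(4\pi)^{-n/2}e^{-r^2/4}\,n\omega_nr^{n-1}dr$ on $[0,\infty)$. It satisfies
\begin{equation}\label{eq: moments}
\int d\mathfrak g=1\,,\qquad\int\frac{r^2}4\,d\mathfrak g=\frac n2\,.
\end{equation}
Assume that $\theta(x)<\infty$ and that the Borel set $S$ has density $1$ at $x$. By the definition of $\theta$, for all $R<\infty$ and all continuous functions $f$,
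\begin{equation}\label{eq: gauss}
\lim_{s\to0}\;\frac{(4\pi s)^{-n/2}}{\theta(x)}\int_{S\cap B_{R\sqrt s}(x)}f\Big(\frac{d_x}{\sqrt s}\Big)\,e^{-d_x^2/4s}\,d\m=\int_0^Rf\,d\mathfrak g\,.
\end{equation}

\section{The heat flow}\label{sec: heat}

\subsection{Setting and aim}
Let $P_t$ be the semigroup of the Dirichlet form $\int|\nabla u|^2d\m$. It is symmetric and sub-Markovian. Hence there are Borel kernels $p_t(x,dy)$ of mass at most $1$, such that $P_th(x)=\int h\,dp_t(x,\cdot)$ almost everywhere and the measure $\m(dx)\,p_t(x,dy)$ is symmetric. We do not assume that these kernels have densities.

We suppress long jumps by setting
$$q_t(x,\cdot)=p_t(x,\cdot)|_{B_{2r_0}(x)}+\big(1-p_t(x,B_{2r_0}(x))\big)\,\delta_x\,.$$
This is a symmetric kernel of probability measures. For an absolutely continuous measure $\mu$ we write $q_t\mu=\int q_t(x,\cdot)\,d\mu(x)$. By symmetry,
\begin{equation}\label{eq: bounded}
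\mu\leq C\,\m\quad\text{implies}\quad q_t\mu\leq C\,\m\,.
\end{equation}

The aim of this section is to prove three estimates for these kernels. We put $\lambda(t)=\int_0^te^{-ks}ds$, so that $e^{-kt}=1-k\lambda(t)$.

\subsection{The cost of diffusion}

\begin{lem}\label{lem: cost}
Let $s>0$. For almost all $x$, and all $z\in Y$ with $d(x,z)\leq r_0$,
$$\int c_z\,dq_s(x,\cdot)\leq c_z(x)+\lambda(s)\cdot(n-kc_z(x))\,.$$
\end{lem}

\begin{proof}
Fix $z\in Y$ and set $H=(M-c_z)_+$. Approximate $(M-\cdot)_+$ by smooth convex functions $F$ which vanish on $[M,\infty)$ and satisfy $-1\leq F'\leq0$. Since $n-kc\geq0$ for $0\leq c\leq M$, the inequality \eqref{eq: chain} gives in the limit
$$\int\langle\nabla H,\nabla u\rangle\,d\m\leq\int u\cdot(n-kM+kH)\,d\m$$
for all integrable, non-negative $u\in W^{1,2}(X)$.

Let $h\geq0$ be bounded with compact support, and set $y(t)=\int H\,P_th\,d\m$. Since $\int P_th\,d\m\leq\int h\,d\m$, we obtain
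$$y'\geq-(n-kM)\int h\,d\m-ky\,.$$
We integrate this inequality. As $h$ was arbitrary, we get
$$P_sH\geq e^{-ks}H-(n-kM)\,\lambda(s)$$
almost everywhere. In other words, for almost all $x$,
\begin{equation}\label{eq: trunc}
M-\int H\,dp_s(x,\cdot)\leq(M-H(x))+\lambda(s)\cdot\big(n-k(M-H(x))\big)\,.
\end{equation}
Both sides are continuous in $z$. So the exceptional set of points $x$ can be chosen independently of $z$.

Assume $d(x,z)\leq r_0$. On $B_{2r_0}(x)$ we have $M-H=c_z$. Outside this ball we have $M-H\geq c_z(x)$, and also $M\geq c_z(x)$. Therefore the left hand side of \eqref{eq: trunc} is at least $\int c_z\,dq_s(x,\cdot)$.
\end{proof}

\subsection{A lower bound}
The next lemma is a local version of \cite{CY}.

\begin{lem}\label{lem: cy}
For small $t>0$ there are numbers
$$\alpha(t)=\frac1{2t}-\frac K6+o(1)\,,\qquad\beta(t)=(1+o(1))\,(4\pi t)^{-n/2}$$
such that the function $G_t(x,y)=\beta(t)\,e^{-\alpha(t)c(x,y)}$ satisfies, for almost all $x\in Y$,
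$$p_t(x,dy)\geq\frac{G_t(x,y)}{\theta(x)}\,\m(dy)\quad\text{on }B_{2r_0}(x)\,.$$
\end{lem}

\begin{proof}
Define
$$\alpha(t)=\frac1{2\lambda(t)}-\frac k2\,,\qquad g_t(c)=(4\pi\lambda(t))^{-n/2}\,e^{-\alpha(t)c}\,.$$
Then $\alpha$ is positive and has the stated expansion. We have $\alpha'=-\alpha(2\alpha+k)$ and $\lambda'/\lambda=2\alpha$. Denoting derivatives of $g_t$ in $c$ by primes, we deduce
\begin{equation}\label{eq: model}
\partial_tg_t=2c\,g_t''+(n-kc)\,g_t'\,.
\end{equation}

Fix $t$ so small that $s\mapsto g_s(M)$ is increasing on $(0,2t]$, and put $\delta=2g_t(M)$. Choose a smooth, convex, non-decreasing function $\Phi$ which vanishes on $[0,\delta]$ and satisfies $v-2\delta\leq\Phi(v)\leq v$ for all $v\geq 0$. For small $\tau>0$ and $0<s\leq t+\tau$, the function $F_s=\Phi\circ g_s$ is non-increasing and vanishes on $[M,\infty)$. By \eqref{eq: model} and the convexity of $\Phi$,
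$$\partial_sF_s\leq2c\,F_s''+(n-kc)\,F_s'\,.$$

Let $x\in Y$, and let $h\geq0$ be continuous with compact support. By \eqref{eq: chain}, the function
$$s\mapsto\int F_s(c_x)\,P_{t+\tau-s}h\,d\m$$
is non-increasing on $[\tau,t+\tau]$. Hence
$$\int F_{t+\tau}(c_x)\,h\,d\m\leq\int_{B_{3r_0}(x)}g_\tau(c_x)\,P_th\,d\m\,.$$
Suppose that $\theta(x)<\infty$ and that $x$ is a Lebesgue point of the bounded function $P_th$. As $\tau\to0$, the right hand side converges to $\theta(x)\,P_th(x)$. This follows from \eqref{eq: gauss}, the Gaussian tails being controlled by \eqref{eq: bg}.

Using a countable dense family of functions $h$, we conclude that, for almost all $x\in Y$,
$$\theta(x)\,p_t(x,dy)\geq\big(g_t(c(x,y))-4g_t(M)\big)\,\m(dy)\,.$$
For $y\in B_{2r_0}(x)$ we have $g_t(M)\leq e^{-2r_0^2\alpha(t)}g_t(c(x,y))$. So the lemma holds with $\beta(t)=(1-4e^{-2r_0^2\alpha(t)})(4\pi\lambda(t))^{-n/2}$.
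\end{proof}

\subsection{Almost optimal pairs}
For a bounded Lipschitz function $\phi$ on $X$, let
$$Q_t\phi(z)=\inf_{y\in X}\Big(\phi(y)+\frac{c(y,z)}t\Big)\,,\qquad Q_0\phi=\phi\,,$$
be its Hopf--Lax evolution. This function is bounded and Lipschitz on $[0,1]\times X$. By \cite[Section 3]{AGS1}, it satisfies almost everywhere
\begin{equation}\label{eq: hj}
\partial_tQ_t\phi+\tfrac12|\nabla Q_t\phi|^2\leq0\,.
\end{equation}
We define the \emph{excess} of a pair of points by
$$E_\phi(y,z)=c(y,z)+\phi(y)-Q_1\phi(z)\geq0\,.$$
The next lemma says that there are few pairs with small excess. Its proof is the method of \cite{Davies}.

\begin{lem}\label{lem: davies}
For all small $\tau>0$, all bounded Lipschitz functions $\phi$ and all non-negative $u,w\in L^2(\m)$,
$$\int_Y\int_{B_{2r_0}(y)}e^{(c-E_\phi)(y,z)/2\tau}\;\frac{G_\tau(y,z)}{\theta(y)}\;u(y)\,w(z)\,d\m(z)\,d\m(y)\leq\|u\|_2\,\|w\|_2\,.$$
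\end{lem}

\begin{proof}
Write $Q=Q_t\phi$ and $h=h_t=P_{\tau t}(e^{-\phi/2\tau}u)$. Set $I(t)=\int e^{Q/\tau}h^2\,d\m$. This function is continuous on $[0,1]$ and locally Lipschitz on $(0,1]$, and $I(0)=\|u\|_2^2$. For almost all $t$, by Young's inequality and \eqref{eq: hj},
\begin{align*}
I'(t)&=\int e^{Q/\tau}\Big(\frac{h^2}\tau\,\partial_tQ-2\tau|\nabla h|^2-2h\langle\nabla h,\nabla Q\rangle\Big)\,d\m\\
&\leq\frac1\tau\int e^{Q/\tau}h^2\Big(\partial_tQ+\frac12|\nabla Q|^2\Big)\,d\m\leq0\,.
\end{align*}
Thus $\|e^{Q_1\phi/2\tau}h_1\|_2\leq\|u\|_2$. Pairing with $w$ and using the symmetry of $P_\tau$, we get
$$\int\!\!\int e^{(Q_1\phi(z)-\phi(y))/2\tau}\,u(y)\,w(z)\,p_\tau(y,dz)\,d\m(y)\leq\|u\|_2\,\|w\|_2\,.$$
Since $Q_1\phi(z)-\phi(y)=(c-E_\phi)(y,z)$, the claim follows from Lemma \ref{lem: cy}.
\end{proof}

\section{Transport from a diffused measure}\label{sec: gain}

\subsection{Setting and aim}
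Let $\mu=\rho\,\m$ and $\nu=\sigma\,\m$ be probability measures on $Y_0$ with finite entropy. We assume that they have an optimal coupling $\pi$ concentrated on pairs $(x,z)$ with $d(x,z)\leq r_0$. We set
\begin{equation}\label{eq: a}
W=W_2(\mu,\nu)\,,\qquad a=e^{KW^2/6n}\cdot\frac{\UU(\nu)}{\UU(\mu)}\,.
\end{equation}
This section is devoted to the following result.

\begin{prop}\label{prop: evi}
Under these assumptions,
$$\limsup_{s\to0}\frac{W_2^2(q_s\mu,\nu)-W^2}{2s}\leq n-\frac K3W^2-na\,.$$
\end{prop}

Consider the probability measure $\pi_s(dx,dy,dz)=\pi(dx,dz)\,q_s(x,dy)$. Its $(y,z)$-marginal couples $q_s\mu$ and $\nu$. By the Kantorovich duality, \cite[Theorem 5.10]{Villani},
\begin{align*}
\tfrac12W_2^2(q_s\mu,\nu)&=\sup_\phi\int\big(Q_1\phi(z)-\phi(y)\big)\,d\pi_s\\
&=\int c(y,z)\,d\pi_s-\inf_\phi\int E_\phi(y,z)\,d\pi_s\,,
\end{align*}
where $\phi$ runs through the bounded Lipschitz functions. Lemma \ref{lem: cost} shows that
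$$\int c(y,z)\,d\pi_s\leq\tfrac12W^2+\lambda(s)\cdot\big(n-\tfrac K3W^2\big)\,.$$
Since $\lambda(s)/s\to1$, Proposition \ref{prop: evi} is a consequence of the next lemma.

\subsection{The mean excess}

\begin{lem}\label{lem: gain}
We have
$$\liminf_{s\to0}\;\frac1s\,\inf_\phi\int E_\phi(y,z)\,d\pi_s\geq na\,.$$
\end{lem}

\begin{proof}
Fix $R>1$ and $\eta>0$. Let $s$ be small, with $R\sqrt s<r_0$, and put $\tau=as$. Let $Z$ be the set of pairs $(x,z)\in Y_0\times Y_0$ with
$$d(x,z)\leq r_0\,,\qquad\theta(x)<\infty\,,\qquad|\log\rho(x)|+|\log\sigma(z)|\leq R\,.$$
Define
\begin{align*}
S_x&=\{y\in X:\ \rho(y)\geq e^{-\eta}\rho(x)\,,\ \theta(y)\leq e^\eta\theta(x)\}\,,\\
D_s&=\{(x,y,z):\ (x,z)\in Z\,,\ y\in S_x\cap B_{R\sqrt s}(x)\}\,.
\end{align*}
Measurable functions are approximately continuous almost everywhere. So $S_x$ has density $1$ at $x$, for $\mu$-almost all $x$.

On $D_s$ we consider the measure
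$$d\Lambda_s=\frac{G_s(x,y)}{\theta(x)}\,\m(dy)\,\pi(dx,dz)$$
and the positive, finite function
$$\zeta(x,y,z)=\sqrt{\rho(y)\sigma(z)}\cdot e^{c(y,z)/2\tau}\cdot\frac{G_\tau(y,z)}{\theta(y)}\cdot\frac{\theta(x)}{\sigma(z)\,G_s(x,y)}\,.$$
By Lemma \ref{lem: cy}, we have $\Lambda_s\leq\pi_s$.

In the product $\zeta\,d\Lambda_s$ the factors $\theta(x)$ and $G_s(x,y)$ cancel. The $z$-marginal of $\pi/\sigma(z)$ is at most $\m$. Moreover, $y\in Y$ and $d(y,z)<2r_0$ on $D_s$. Hence Lemma \ref{lem: davies}, applied to $u=\sqrt\rho$ and $w=\sqrt\sigma$, gives
\begin{equation}\label{eq: one}
\int_{D_s}\zeta\,e^{-E_\phi(y,z)/2\tau}\,d\Lambda_s\leq1\,.
\end{equation}
The inequality $e^v\geq1+v$, for $v=\log\zeta-E_\phi/2\tau$, reads
$$\frac{E_\phi}{2\tau}\geq1+\log\zeta-\zeta\,e^{-E_\phi/2\tau}\,.$$
We integrate it with respect to $\Lambda_s$. Using $E_\phi\geq0$ and \eqref{eq: one}, we obtain
\begin{equation}\label{eq: key}
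\frac1{2\tau}\int E_\phi\,d\pi_s\geq\int_{D_s}(1+\log\zeta)\,d\Lambda_s-1\,.
\end{equation}
The right hand side does not depend on $\phi$.

It remains to estimate $\log\zeta$. It equals
\begin{multline*}
\tfrac12\log\rho(y)-\tfrac12\log\sigma(z)+\log\frac{\theta(x)}{\theta(y)}\\
+\Big(\frac1{2\tau}-\alpha(\tau)\Big)c(y,z)+\log\frac{\beta(\tau)}{\beta(s)}+\alpha(s)\,c(x,y)\,.
\end{multline*}
Set
$$L(x,z)=\tfrac12\log\rho(x)-\tfrac12\log\sigma(z)+\tfrac K6\,c(x,z)-\tfrac n2\log a\,.$$
By the definition of $S_x$ and the expansions of $\alpha$ and $\beta$, we have uniformly on $D_s$
$$\log\zeta\geq L(x,z)+\frac{d^2(x,y)}{4s}-\frac32\eta-o(1)\,,$$
and also $G_s(x,y)=(1+o(1))(4\pi s)^{-n/2}e^{-d^2(x,y)/4s}$.

The lower bound for $\log\zeta$ is uniformly bounded on $D_s$. For $\pi$-almost every $(x,z)$, the corresponding slice of $\Lambda_s$ has mass at most $1$. So we may apply \eqref{eq: gauss} in the variable $y$ and dominated convergence in $(x,z)$. We find that the lower limit of the right hand side of \eqref{eq: key} is at least
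$$\mathfrak g([0,R])\int_Z\Big(1+L-\frac32\eta\Big)\,d\pi+\pi(Z)\int_0^R\frac{r^2}4\,d\mathfrak g-1\,.$$

The entropies of $\mu$ and $\nu$ are finite, so $L$ is $\pi$-integrable. By the choice of $a$ in \eqref{eq: a},
$$\int L\,d\pi=\tfrac12(\Ent\mu-\Ent\nu)+\tfrac K{12}W^2-\tfrac n2\log a=0\,.$$
Now let $\eta\to0$ and $R\to\infty$. By \eqref{eq: moments}, the lower bound above converges to $n/2$. Since $2\tau=2as$, the lemma follows.
\end{proof}

This completes the proof of Proposition \ref{prop: evi}.

\section{Convexity of the entropy}\label{sec: convex}

\subsection{Setting and aim}
We are going to prove:

\begin{prop}\label{prop: convex}
Let $\nu_0,\nu_1$ be probability measures with compact supports and finite entropy. Then $\frac KnW_2^2(\nu_0,\nu_1)<\pi^2$, and $\nu_0,\nu_1$ are joined by a geodesic satisfying \eqref{eq: cde}.
\end{prop}

We may assume that $\ell=W_2(\nu_0,\nu_1)$ is positive. Let $D$ be the diameter of $\supp\nu_0\cup\supp\nu_1$, and let $Y_0$ be the closed $(D+1)$-neighborhood of this set. We use the radius $r_0$ which belongs to this choice of $Y_0$.

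\subsection{Minimizing chains}
Fix an integer $J\geq 2$ with $(D^2+1)/J\leq r_0^2$. For $\mathbf x=(x_0,\dots,x_J)\in X^{J+1}$ put
$$\mathcal A(\mathbf x)=J\sum_{i=1}^Jd^2(x_{i-1},x_i)\,.$$
Let $\epsilon>0$. We call a probability measure $\Pi$ on $X^{J+1}$ \emph{admissible} if its marginals $\mu_0,\dots,\mu_J$ satisfy
$$\mu_0=\nu_0\,,\qquad\mu_J=\nu_1\,,\qquad\mu_i\leq\m/\epsilon\quad\text{for }0<i<J\,.$$

\begin{lem}\label{lem: chain}
For all small $\epsilon$ there is an admissible $\Pi$ which minimizes $\int\mathcal A\,d\Pi$. It has the following properties.
\begin{enumerate}
\item[(a)] $\Pi$-almost all chains lie in $Y_0$ and satisfy $d(x_{i-1},x_i)\leq r_0$.
\item[(b)] The couplings of $\mu_{i-1}$ and $\mu_i$ induced by $\Pi$ are optimal. For $0<i<J$, the measure $\mu_i$ minimizes $W_2^2(\cdot,\mu_{i-1})+W_2^2(\cdot,\mu_{i+1})$ among the probability measures bounded by $\m/\epsilon$.
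\item[(c)] As $\epsilon\to0$, each distance $W_2(\mu_{i-1},\mu_i)$ converges to $\ell/J$.
\end{enumerate}
\end{lem}

\begin{proof}
Split an optimal coupling of $\nu_0$ and $\nu_1$ into finitely many pieces with small supports. For each piece, distribute $x_1,\dots,x_{J-1}$ uniformly on small balls centered at equally spaced points of a geodesic joining a pair in its support. The resulting measure is admissible for all small $\epsilon$, and its energy is as close to $\ell^2$ as we wish. Minimizers exist, since admissibility is a weakly closed condition and the sublevel sets of the energy are tight.

Statement (b) follows from minimality by gluing couplings. The numbers $W_i=W_2(\mu_{i-1},\mu_i)$ satisfy $\sum W_i\geq\ell$ and $\limsup_{\epsilon\to0}J\sum W_i^2\leq\ell^2$. This implies (c).

For (a) it suffices to show that $\mathcal A\leq D^2+1$ holds $\Pi$-almost everywhere. Choose $\delta>0$ with the following property. If $y_0,\dots,y_J$ are equally spaced on a geodesic from $\supp\nu_0$ to $\supp\nu_1$, and $x_i\in B_\delta(y_i)$ for all $i$, then $\mathcal A(\mathbf x)<D^2+1$. Let $\epsilon$ be so small that all $\delta$-balls with centers in $Y_0$ have measure larger than $2\epsilon$. For $0<i<J$, let $T_i$ be the set on which the density of $\mu_i$ is at least $1/(2\epsilon)$. Then $\m(T_i)\leq2\epsilon$.

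Assume that $\{\mathcal A>D^2+1\}$ has positive measure. Then so has its intersection with $\{x_0\in B_\delta(y_0),\,x_J\in B_\delta(y_J)\}$, for some $y_0,\dots,y_J$ as above. Take a small multiple of this part of $\Pi$. Keep its endpoints $x_0,x_J$, and redistribute each intermediate point $x_i$ uniformly on $B_\delta(y_i)\setminus T_i$. The new measure is admissible and has smaller energy, a contradiction.
\end{proof}

\subsection{The proof of Proposition \ref{prop: convex}}
Let $\Pi$ be as in Lemma \ref{lem: chain}. All its marginals have finite entropy, so the numbers $u_i=\UU(\mu_i)$ are positive.

Fix $0<i<J$ and write $W_\pm=W_2(\mu_i,\mu_{i\pm1})$. By \eqref{eq: bounded}, the measure $q_s\mu_i$ is a competitor in Lemma \ref{lem: chain} (b). Hence
$$\sum_\pm\big(W_2^2(q_s\mu_i,\mu_{i\pm1})-W_\pm^2\big)\geq0\,.$$
By (a) and (b), Proposition \ref{prop: evi} applies to both summands. We obtain
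\begin{equation}\label{eq: three}
\sum_\pm e^{KW_\pm^2/6n}\,u_{i\pm1}\leq\sum_\pm\Big(1-\frac K{3n}W_\pm^2\Big)\,u_i\,.
\end{equation}

Fix $K'<K$ and set $\vartheta'=K'\ell^2/n$. For $h=\ell/J$ and all large $J$,
$$e^{-Kh^2/6n}\Big(1-\frac{Kh^2}{3n}\Big)=1-\frac{K\ell^2}{2nJ^2}+O(J^{-4})<\sn_{\vartheta'}'(1/J)=:b\,.$$
Thus, if $J$ is large and then $\epsilon$ is small, \eqref{eq: three} and Lemma \ref{lem: chain} (c) give
$$u_{i-1}+u_{i+1}\leq2b\,u_i\,,\qquad0<i<J\,.$$

We compare this with the sequence $s_i=\sn_{\vartheta'}(i/J)$, which satisfies $s_{i-1}+s_{i+1}=2b\,s_i$. Put $v_i=s_{i+1}u_i-s_iu_{i+1}$. Then $v_0=s_1u_0>0$, and $v_i\geq v_{i-1}$ whenever $s_i\geq0$. By induction,
$$v_i\geq s_1u_0\quad\text{and}\quad s_{i+1}>0\qquad\text{for }0\leq i<J\,.$$
For large $J$ this forces $\vartheta'<\pi^2$. Using $s_1s_J=s_{j+1}s_{J-j}-s_js_{J-j-1}$, we further get, for $0<i<J$,
$$\frac{u_i}{s_i}-\frac{u_J}{s_J}=\sum_{j=i}^{J-1}\frac{v_j}{s_js_{j+1}}\geq\sum_{j=i}^{J-1}\frac{s_1u_0}{s_js_{j+1}}=\frac{s_{J-i}}{s_is_J}\,u_0\,.$$
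That is,
\begin{equation}\label{eq: discrete}
\UU(\mu_i)\geq\frac{s_{J-i}}{s_J}\,\UU(\nu_0)+\frac{s_i}{s_J}\,\UU(\nu_1)\,.
\end{equation}

All these measures live on the compact set $Y_0$. We pass to subsequences, letting first $\epsilon\to0$ and then $J\to\infty$ along powers of $2$. By Lemma \ref{lem: chain} (c), the chains converge to a geodesic from $\nu_0$ to $\nu_1$. Since $\UU$ is upper semi-continuous, \eqref{eq: discrete} shows that this geodesic satisfies \eqref{eq: cde} with $\vartheta'$ in place of $\vartheta$. This holds first at dyadic times and then at all times.

Finally, let $K'\uparrow K$. As $\UU\leq\m(Y_0)^{1/n}$ along these geodesics, the numbers $\vartheta'$ stay away from $\pi^2$. Hence $\vartheta<\pi^2$, and a limit geodesic satisfies \eqref{eq: cde}. This proves Proposition \ref{prop: convex}.

\subsection{The proof of Theorem \ref{thm: general}}
In view of Theorem \ref{thm: eks}, we only have to remove the assumption of compact supports from Proposition \ref{prop: convex}.

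Fix $o\in X$ and $r>1$. Apply \eqref{eq: cde} to the uniform distributions on $B_1(o)$ and $B_r(o)$ at the time $t=1/r$. The measure $\nu_t$ is concentrated on $B_3(o)$, so $\UU(\nu_t)\leq\m(B_3(o))^{1/n}$. The coefficient of $\UU(\nu_1)$ is at least $t\,e^{-\sqrt{|\vartheta|}}$. Therefore $\m(B_r(o))$ grows at most exponentially in $r$.

Choose $C$ such that $e^{-Cd_o}\m$ is a finite measure. The entropy with respect to this measure differs from $\Ent\mu$ by $C\int d_o\,d\mu$. Consequently, on families with bounded second moments, $\UU$ is bounded and upper semi-continuous under weak convergence.

Let now $\nu_0,\nu_1$ have finite second moments and finite entropy. Their normalized restrictions to $B_r(o)$ converge to them in $W_2$ and in entropy as $r\to\infty$. Proposition \ref{prop: convex} joins these restrictions by geodesics, whose second moments are uniformly bounded. A subsequence converges weakly at every time to a geodesic from $\nu_0$ to $\nu_1$. As above, the boundedness of $\UU$ gives $\vartheta<\pi^2$, and \eqref{eq: cde} passes to the limit. Thus (2) implies (3), and Theorem \ref{thm: general} is proved.

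\section{Applications}\label{sec: appl}

\subsection{Hausdorff measure}
If $\m=\mathcal H^n$ is locally finite, then its upper $n$-density is at most $1$ almost everywhere, \cite[2.10.19]{Federer}. So \eqref{eq: nc} holds, and Theorem \ref{thm: main} is a special case of Theorem \ref{thm: general}.

By \cite[Theorem 1.1]{LS}, an $RCD(\kappa,2)$ space $(X,d,\mathcal H^2)$ is an Alexandrov space of curvature at least $\kappa$. This proves Corollary \ref{cor: two}.

\subsection{Incomplete manifolds}

\begin{proof}[Proof of Corollary \ref{cor: manifold}]
Let $X$ be the completion of $M$, and let $\m$ be the volume measure, extended by zero. Then $X$ is a length space, and $M$ is an open dense subset of full measure. On $M$ the minimal weak upper gradient is the Riemannian norm of the gradient. Hence $X$ is infinitesimally Hilbertian, it satisfies \eqref{eq: nc}, and $|\nabla d_z|=1$ almost everywhere, for every $z\in X$.

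Call $z\in M$ \emph{good} if almost every point is joined to $z$ by a minimizing geodesic in $M$. By Fubini's theorem, good points are dense. Let $z$ be good. For a unit vector $v$ at $z$, let $T(v)$ be the supremum of the times up to which the geodesic in direction $v$ exists and minimizes. The polar coordinates $(r,v)$ with $0<r<T(v)$ parametrize a subset of full measure injectively. With $\kappa=K/(n-1)$, the volume density $j(r,v)$ satisfies
$$\partial_r\log j\leq(n-1)\,\frac{\sn_\kappa'(r)}{\sn_\kappa(r)}\,.$$
In particular, the Bishop--Gromov inequality holds at all good points. Therefore bounded subsets of $X$ have finite measure and are totally bounded. So $(X,d,\m)$ is a metric measure space in our sense.

Let $\varphi\geq0$ be a Lipschitz function on $X$ with compact support. We integrate by parts along each ray. The boundary term at $T(v)$ has the favorable sign, and we get
$$-\int_0^{T(v)}rj\,\partial_r\varphi\,dr\leq\int_0^{T(v)}\varphi\,\partial_r(rj)\,dr\leq\int_0^{T(v)}\varphi\cdot\Big(n-\frac K3r^2\Big)\,j\,dr\,.$$
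Integration over $v$ yields \eqref{eq: laplace} on all of $X$, for every good point $z$.

If good points $z_i$ converge to an arbitrary point $z\in X$, then $\nabla c_{z_i}$ converges to $\nabla c_z$ weakly in $L^2$ on bounded sets. Hence \eqref{eq: laplace} holds for all $z\in X$, and Theorem \ref{thm: general} applies.
\end{proof}

\end{document}
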